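# The conformal embedding of Galton–Watson trees converging to a stable tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite plane tree has a canonical drawing in the complex plane, its *true form*, which is the preimage of a segment under its Shabat polynomial. We determine the limit of this drawing for large conditioned Galton–Watson trees in the domain of attraction of a stable law of any index $\alpha\in(1,2]$. For $\alpha=2$, the limit is the conformally welded Brownian tree, which Lin and Rohde obtained as the limit of uniform plane trees. For $\alpha<2$, the stable tree admits no conformal welding. The vertices of large degree open up into discs, and the limit is a new random compact set, bounded by a conformally welded stable looptree. In all cases the limiting conformal map is Hölder continuous with every exponent below $1/4$. The main tool is an exact identity for random polynomials whose critical points record the cuts of a fragmentation.

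## 1. Introduction and main results

Cutting a large random tree at random places is a classical way of studying its structure. For Galton–Watson trees with finite variance, the fragments and their genealogy converge to those of the Aldous–Pitman fragmentation of the Brownian tree [2, 4]. Dieuleveut [9] treated offspring distributions attracted to a stable law of index $\alpha\in(1,2)$, using Miermont's fragmentation at branching points [21]. In that case the limit is governed by the vertices of large degree, each of which keeps a positive "width". When the contour of a tree is drawn on a circle, cuts become noncrossing chords [13, 24]. Finite systems of such chords also describe the branching of complex polynomials [25].

We use this last correspondence to answer another question about the same trees: what do they look like in the plane? By the theory of dessins d'enfants, a plane tree has a canonical drawing, in which all sides of all edges have the same harmonic measure [5, 18]. These drawings are not continuous functions of the tree in any obvious sense, and Bishop [6] showed that they approximate every planar continuum.

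The closest earlier result is due to Lin and Rohde [19]. They proved that the Brownian tree has a conformal welding, which is Hölder continuous with an unspecified exponent, and that the drawings of uniform plane trees converge to it. To our knowledge, no limit was known for general offspring distributions, and no limiting object had been constructed for $\alpha<2$.

The goal of this work is to treat every $\alpha\in(1,2]$. Our method does not use [19], and gives a short new proof of those results with an explicit exponent. We first define the discrete and continuous objects, and state the theorems in Section 1.3.

### 1.1. The true form of a discrete tree

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\mathbb D$ be the open unit disc, and put $e(s)=e^{2\pi is}$. We write $g[s]$ for the boundary value, or radial limit, of a function $g$ at $e(s)$. Let $\Sigma$ be the compact class of univalent functions
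$$f(w)=w+\sum_{k\ge1}b_kw^{-k},\qquad |w|>1,$$
and let $K(f)$ be the complement of the image of $f$. Recall that $K(f)\subset\{|z|\le2\}$ and that
$$\operatorname{Area}K(f)=\pi\Big(1-\sum_k k|b_k|^2\Big).\tag{1}$$

Let $T$ be a rooted plane tree with $n$ edges. Following its contour at constant speed maps $\mathbb T$ onto $T$. There is a unique $f_T\in\Sigma$, continuous up to the circle, such that $f_T[s]=f_T[t]$ if and only if $s$ and $t$ have the same image in $T$. The set $K(f_T)$ is the *true form* of $T$. It is the preimage of $[-1,1]$ under the Shabat polynomial $S$, defined by $S(f_T(w))=(w^n+w^{-n})/2$.

### 1.2. The stable tree and its loops

Let $\nu$ be a critical, aperiodic offspring distribution in the domain of attraction of a stable law of index $\alpha\in(1,2]$. Let $\mathcal T_n$ be a $\nu$-Galton–Watson tree conditioned to have $n$ edges, with contour function $C^{[n]}$ and Łukasiewicz path $W^{[n]}$. Duquesne [10] showed that, for a sequence $(a_n)$ regularly varying with index $1/\alpha$,
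$$\big(C^{(n)}_t,X^{(n)}_t\big)_{t\le1}:=\Big(\frac{a_n}{n}C^{[n]}_{2nt},\frac1{a_n}W^{[n]}_{\lfloor (n+1)t\rfloor}\Big)_{t\le1}\xrightarrow{(d)}(H,X).\tag{2}$$
Here $X$ is the normalized excursion of the spectrally positive Lévy process with Laplace exponent $\lambda^\alpha$, and $H$ is its height process. For $\alpha=2$, $X=H$ is $\sqrt2$ times a Brownian excursion. We write $\mathcal T$ for the stable tree coded by $H$, and $p:[0,1]\to\mathcal T$ for the projection.

Let $\mathcal J$ be the set of jump times of $X$, which is empty if $\alpha=2$. For $u\in\mathcal J$, let $\Delta_u$ be the jump at $u$, and set
$$\pi_u(s)=\mathbf 1_{s\ge u}\min\Big(1,\frac{X_u-\inf_{[u,s]}X}{\Delta_u}\Big),\qquad \tau_u(x)=\inf\{s\ge u:\pi_u(s)\ge x\}.$$
The function $\pi_u$ is continuous and nondecreasing. We also see it as a map from $\mathbb T$ onto a copy of $\mathbb T$, called the *loop* of $u$.

Call $[l,r]$ an *excursion interval* if $H_l=H_r<H_s$ for all $s\in(l,r)$. For $0<h<H_t$, let $[l_t(h),r_t(h)]$ be the excursion interval at height $h$ which contains $t$. The following standard properties hold almost surely [11, 12, 16].

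* **(P1)** If $[l,r]$ is an excursion interval, then $X_l=X_r$, and the infimum of $X$ on any compact subset of $(l,r)$ is larger than $X_l$.
* **(P2)** If $\alpha=2$, then $\mathcal T$ is binary. If $\alpha<2$, its branching points are the $p(u)$, $u\in\mathcal J$. The set $p^{-1}(p(u))$ is the support of $d\pi_u$, and its extreme points are $u$ and $\tau_u(1)$.

In particular, $\pi_u$ is constant modulo 1 on the preimage of each component of $\mathcal T\setminus\{p(u)\}$. We call this constant the *attachment point* of the component.

Write $s\approx t$ if $p(s)=p(t)$ and $\pi_u(s)=\pi_u(t)$ modulo 1 for all $u$. The quotient $\mathbb T/{\approx}$ is the Brownian tree if $\alpha=2$, and the stable looptree of Curien and Kortchemski [8] if $\alpha<2$. Since $[l_u(h),r_u(h)]$ decreases to $[u,\tau_u(1)]$ as $h\uparrow H_u$, (P2) shows that $\approx$ is the smallest closed equivalence relation which identifies the endpoints of each excursion interval.

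**Definition 1.1.** A *welding* of $X$ consists of a map $f\in\Sigma$ and univalent maps $\varphi_u:\mathbb D\to\mathbb C$, $u\in\mathcal J$. These maps must have pairwise disjoint images, extend continuously to the circle, and satisfy:

1. $f[s]=f[t]$ if and only if $s\approx t$;
2. $\varphi_u[x]=f[\tau_u(x)]$ for all $u\in\mathcal J$ and $x\in[0,1]$.

Thus the mass measure becomes the harmonic measure seen from infinity, and the normalized length on each loop becomes the harmonic measure seen from $\varphi_u(0)$.

### 1.3. Main results

**Theorem 1.2.** *For every $\alpha\in(1,2]$, almost surely, $X$ has a unique welding. The map $f$ is Hölder continuous on $\{1\le|w|\le2\}$ with every exponent $\beta<1/4$. There is an absolute constant $C$ such that*
$$\mathbb E\int_{\mathbb T}\big|f'((1+y)e(s))\big|^4\,ds\le \frac{C}{y^2}\log\frac2y,\qquad 0<y\le1.\tag{3}$$
*The set $K(f)$ is the union of the domains $\varphi_u(\mathbb D)$ and of its boundary, which is homeomorphic to $\mathbb T/{\approx}$ and has upper Minkowski dimension less than 2.*

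**Theorem 1.3.** *Let $f_n=f_{\mathcal T_n}$. Jointly with (2), we have*
$$\big(f_n,K(f_n)\big)\xrightarrow[n\to\infty]{(d)}\big(f,K(f)\big),$$
*for locally uniform convergence on $\{|w|>1\}$ and the Hausdorff distance. Moreover:*

* *if $\alpha=2$, the convergence of $f_n$ holds uniformly on $\{|w|\ge1\}$;*
* *if $\alpha<2$, then jointly, for each $i$, the position of the vertex of $i$th largest degree converges to $\varphi_{u_i}(0)$, where $u_i$ is the time of the $i$th largest jump of $X$.*

For $\alpha<2$, the limit of the true forms therefore has nonempty interior. Informally, the edges at a vertex of large degree keep a macroscopic length and fill a disc, like the spokes of a wheel. This cannot be avoided: we will see in Section 3.1 that no $f\in\Sigma$ is constant on $p^{-1}(p(u))$. We do not determine the optimal Hölder exponent or the exact dimension.

Section 2 contains preliminary results, the main one being the bound (3) for a family of random polynomials. In Section 3, we deduce the existence of a welding, and prove that it is the only solution of a weak, linear form of the gluing conditions. In Section 4, we check that limits of true forms satisfy these conditions.

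## 2. Preliminary results

### 2.1. Regularity of the coding functions

Fix $0<\gamma<\min(1/4,1-1/\alpha)$.

**Lemma 2.1.** *There is a tight sequence of random variables $A_n$ such that, for all $s,t$ and all $i<j$,*
$$|C^{(n)}_s-C^{(n)}_t|\le A_n|s-t|^\gamma,\qquad W^{[n]}_i-W^{[n]}_j\le A_na_n\Big(\frac{j-i}n\Big)^\gamma .$$

*Proof.* The first bound is Marzouk's Hölder estimate [20], which holds for every exponent below $1-1/\alpha$.

For the second, let $W$ be the unconditioned walk. Its steps $\xi$ are centered and at least $-1$, so $\mathbb Ee^{-\lambda\xi}\le1+C\,\mathbb E\min(\lambda^2\xi^2,\lambda|\xi|)$ for bounded $\lambda\geq0$. For $\lambda=1/a_\ell$, the last expectation is $O(1/\ell)$. Hence $\mathbb P(W_\ell<-xa_\ell)\le Ce^{-x}$.

By the local limit theorem, the same bound holds for any increment of length $\ell\le n/2$ of the bridge obtained by conditioning on $W_{n+1}=-1$. Apply it to all dyadic intervals of such lengths, with $x=x_0+2\log(n/\ell)$. The total probability of failure is $O(e^{-x_0})$. Since $a_\ell/a_n\le C(\ell/n)^{1/3}$, decomposing $[i,j]$ into dyadic intervals gives the bound for the bridge. The path $W^{[n]}$ is a cyclic shift of this bridge. ∎

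We say that a measure $\mu$ on $\mathbb T$ is *$A$-regular above scale $\eta$* if $\mu(I)\le A|I|^\gamma$ for all arcs $I$ of length at least $\eta$. It is *regular* if this holds with $\eta=0$ for some $A$.

Letting $n\to\infty$ in Lemma 2.1, we find an a.s. finite $A$ such that
$$|H_s-H_t|\le A(t-s)^\gamma,\qquad X_s-X_t\le A(t-s)^\gamma\qquad(s<t).\tag{4}$$
Hence the images of Lebesgue measure under $l_t$, $r_t$ and $\tau_u$ are regular. Regular measures have finite logarithmic energy, so their supports have positive capacity.

### 2.2. Reduced trees

Let $(t_i)$ be i.i.d. uniform times, independent of $X$. Let $\mathcal R(M)$ be the subtree of $\mathcal T$ spanned by the root and $p(t_1),\dots,p(t_M)$. If $p(u)$, $u\in\mathcal J$, is a branching point of $\mathcal R(M)$, the attachment points of the incident edges cut the loop of $u$ into *loop arcs*. The *width* of a loop arc is its length multiplied by $\Delta_u$.

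**Lemma 2.2.** *There is a constant $C$ such that, almost surely, for all large $M$, all edge lengths and all widths of loop arcs in $\mathcal R(M)$ are at least $M^{-C}$, and every arc of $\mathbb T$ of length $M^{-1/2}$ contains one of $t_1,\dots,t_M$.*

*Proof.* The last assertion is classical. Each edge is an edge of the tree spanned by the root and at most three sample points, and each loop arc is determined by the root and two sample points. By the Borel–Cantelli lemma, it suffices to show that, for some $c>0$, an edge of $\mathcal R(k)$ with $k\le3$, or a loop arc of $\mathcal R(2)$, is smaller than $\delta$ with probability $O(\delta^c)$.

Let $\mathbf N$ be the excursion measure and $\sigma$ the duration. By scaling, we may prove this under the finite measure $e^{-\sigma}\mathbf N(dX)\,dt_1\cdots dt_k$, where $t_i\in[0,\sigma]$. Under this measure, the edge lengths are i.i.d. exponential variables given the shape [11, Theorem 3.2.1].

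For the loop arcs, recall that during the descent which follows a jump $\Delta$, the excursions above the running infimum form a Poisson process on $[0,\Delta]$ with intensity $dx\otimes\mathbf N$. We mark two of them and use $\mathbf N(1-e^{-\sigma})=1$. The three widths then have density proportional to $(x+y+z)^{-1-\alpha}e^{-(x+y+z)}$. Their minimum is below $\delta$ with probability $O(\delta^{2-\alpha})$. ∎

### 2.3. Boundary values

For $g(z)=\sum_k g_kz^k$ on $\mathbb D$, put $\|g\|^2=\sum_k k|g_k|^2=\pi^{-1}\int_{\mathbb D}|g'|^2$. The next lemma also applies to $f\in\Sigma$, through the function $f(1/z)-1/z$, whose norm is at most 1.

**Lemma 2.3.** (i) *If $\mu$ is $A$-regular above scale $\eta$, and $\eta\le y\le1/4$, then*
$$\int\mu(ds)\int_{1-y}^{1-\eta}|g'(\rho e(s))|\,d\rho\le CA\|g\|\,y^{\gamma/2}.$$
*In particular, if $\mu$ is regular and $\|g\|<\infty$, radial limits exist $\mu$-a.e. and in $L^1(\mu)$.*

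(ii) *Suppose that $g_n\to g$ locally uniformly and $\sup_n\|g_n\|<\infty$. Let $s_n$ be maps from a bounded interval to $\mathbb T$ which converge a.e. to $s$. Suppose that the image of Lebesgue measure under $s_n$ is $A$-regular above a scale $\eta_n\to0$. Then*
$$g_n\big((1-\eta_n)e(s_n(x))\big)\longrightarrow g[s(x)]\quad\text{in }L^1(dx).$$

*Proof.* For dyadic $\delta\in(\eta,2y)$, divide the annulus $\{\delta/2\le1-|z|\le\delta\}$ into boxes $Q$ lying over arcs $I_Q$ of length $\delta$. Put $\sigma_Q=\delta\sup_Q|g'|$. The mean value inequality gives $\sum_Q\sigma_Q^2\le C\|g\|^2$. By Cauchy–Schwarz, $\sum_Q\sigma_Q\mu(I_Q)\le CA\|g\|\delta^{\gamma/2}$. Summing over $\delta$ proves (i).

For (ii), the image measure under $s$ is also regular. By (i), we may replace both radii by $1-y$ at a cost $O(y^{\gamma/2})$. At this radius, dominated convergence applies. ∎

### 2.4. Random polynomials

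Fix $J\ge2$ and positive integers $k_1,\dots,k_J$ with sum $N$. A *lamination* is a family of $J-1$ disjoint chords of the closed disc, with faces labeled so that face $i$ meets $\mathbb T$ in a set of length $k_i/N$. One may think of the chords as cuts and of the faces as fragments. Each chord can be rotated slightly without changing these lengths. This gives local coordinates, hence a Lebesgue measure, on the set of laminations. We call its normalization the *uniform law*.

**Coding by a bridge.** We recall a construction from [1, 3]. Given a lamination and a point $s_0\in\mathbb T$, let $U_i$ be the first time, starting from $s_0$, at which face $i$ is met. Extend periodically the function
$$Y(s)=\sum_{i=1}^Jk_i\big(\mathbf 1_{U_i\le s}-s\big),\qquad 0\le s\le1.\tag{5}$$
The chord through which face $i$ is entered joins $U_i$ to the first later time at which $Y$ returns to $Y(U_i-)$. A fraction $x$ of the boundary of face $i$ has been covered when $Y$ first reaches $Y(U_i)-xk_i$ after $U_i$.

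Conversely, for generic $(U_i)$, these rules recover the lamination, and $s_0$ is the $U_i$ which minimizes $Y(U_i-)$. This correspondence is locally a translation. Thus i.i.d. uniform times $U_i$ produce a uniform lamination.

**The associated polynomial.** Take $\{|w|\ge1\}$, identify the endpoints of each chord, and glue a unit disc to each face proportionally to arc length. The endpoints of a chord differ by a multiple of $1/N$. Hence $w^N$ extends to the $i$th disc as a unimodular multiple of $z^{k_i}$, and we obtain a branched covering of the plane. Uniformization gives $f\in\Sigma$, conformal maps $\varphi_i$ of the discs, and a polynomial
$$P(z)=\prod_{i=1}^J(z-\zeta_i)^{k_i},\qquad\sum_ik_i\zeta_i=0,\qquad P(f(w))=w^N.\tag{6}$$
Apart from its multiple roots, $P$ has $J-1$ critical points $z_j$, one for each chord. If that chord has an endpoint $s_j$, the critical value is $v_j=e(Ns_j)$.

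Conversely, suppose that a polynomial of the form (6) has distinct values $v_j$ on the unit circle. Then $\{|P|\le1\}$ is a connected union of $J$ closed Jordan domains touching at the $z_j$, so $P$ comes from a unique lamination. For $k_i\equiv1$, this is the correspondence of [25].

We use the following form of Riemann's existence theorem [18, Chapter 5]. The configurations $(\zeta_i),(z_j)$ for which the $v_j=P(z_j)$ are distinct and nonzero form a finite, unramified, holomorphic covering of the set of such vectors $v$. Locally, the $\zeta_i$ are algebraic functions of $v$, and we write $\partial_j=\partial/\partial v_j$. Whenever all $|v_j|\le1$, the last equation in (6) defines a map $f\in\Sigma$, and all the $\zeta_i$ and $z_j$ belong to $K(f)$.

The uniform law is therefore obtained by taking the $v_j$ i.i.d. uniform on the unit circle, and then a uniform point of the fiber. Let $\mathbb E$ denote the corresponding expectation. Define $\mathbb E_j$ in the same way, except that $v_j$ is uniform in $\mathbb D$. Sending $v_j$ to 0 merges two faces, that is, it undoes the $j$th cut.

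**Lemma 2.4.** *If $\Phi$ is a homogeneous polynomial of degree $m$ in $(\zeta_i)$, then*
$$m\,\mathbb E|\Phi|^2=N\sum_j\mathbb E_j|\partial_j\Phi|^2.\tag{7}$$
*Moreover, with $b_1$ the first coefficient of $f$,*
$$\partial_jf(w)=\frac{\partial_jb_1}{f(w)-z_j}.\tag{8}$$

*Proof.* Let $S(v)$ be the average of $|\Phi|^2$ over the fiber, and put $\rho_j=|v_j|$. Since $v$ is homogeneous of degree $N$ in $(\zeta_i)$,
$$\sum_j\rho_j\,\partial_{\rho_j}S=\frac{2m}NS.\tag{9}$$

Fix distinct values $v_i$, $i\ne j$, on the circle. As a function of $v_j\in\overline{\mathbb D}$, $S$ is smooth away from 0 and the $v_i$. Its Laplacian is four times the fiber average of $|\partial_j\Phi|^2$. Near an exceptional point $v_*$, the branches of $\Phi$ are bounded and have Puiseux expansions, so $|\nabla S|=O(|v_j-v_*|^{c-1})$ for some $c>0$. These points therefore contribute nothing to Green's formula, which reads
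$$\frac1{2\pi}\int_{|v_j|=1}\partial_{\rho_j}S\,|dv_j|=\frac2\pi\int_{\mathbb D}\big(\text{fiber average of }|\partial_j\Phi|^2\big).$$

Along the circle $|v_j|=1$, the real and imaginary parts of the branches of $\Phi$ are bounded semialgebraic functions, whose complexity is bounded independently of the other $v_i$. Their total variations are thus uniformly bounded. Hence each term of (9) is integrable on the torus, and integrating (9) gives (7).

For (8), note that $\partial_jP$ has degree at most $N-2$. It vanishes to order at least $k_i-1$ at $\zeta_i$. It also vanishes at $z_i$ for $i\ne j$, since $P'(z_i)=0$ and $v_i$ is fixed. Thus $\partial_jP/P'=-c/(z-z_j)$ for some $c$. Differentiating $P(f(w))=w^N$ gives $\partial_jf=c/(f-z_j)$, and the coefficient of $1/w$ identifies $c$ as $\partial_jb_1$. ∎

We can now prove the key estimate.

**Proposition 2.5.** *The map $f$ of a uniform lamination satisfies (3), with a constant independent of $J$ and $(k_i)$. For $\beta<1/4$, the fourth moment of its $\beta$-Hölder norm on $\{1\le|w|\le2\}$ is bounded by a constant depending only on $\beta$.*

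*Proof.* Write $I_q(g,\rho)=\int_{\mathbb T}|g(\rho e(s))|^qds$. We first show that, for all $f\in\Sigma$, $z\in K(f)$ and $y\le1$,
$$I_4\Big(\frac{f'}{f-z},1+y\Big)\le \frac C{y^3}\log\frac2y.\tag{10}$$
Koebe's theorem gives $|f(w)-z|\ge(|w|-1)|f'(w)|/4$, and the distortion theorem gives $|f'(w)|\ge1-|w|^{-2}$. So $f$ maps $\{1+y/2<|w|<1+y\}$ injectively into $\{\xi:cy^2\le|\xi-z|\le6\}$. The area integral of $|f'/(f-z)|^2$ over the first annulus is thus at most $C\log(2/y)$. As integral means decrease with $\rho$, we get $I_2(f'/(f-z),1+y)\le Cy^{-1}\log(2/y)$. Together with the bound $|f'/(f-z)|\le4/y$ on $|w|=1+y$, this proves (10).

The coefficient $b_1$ is homogeneous of degree 2, and $|b_1|\le1$. By (7),
$$N\sum_j\mathbb E_j|\partial_jb_1|^2\le2.\tag{11}$$

Now write $f'(w)^2=\sum_{m\ge0}c_mw^{-m}$, where $c_m$ is a homogeneous polynomial of degree $m$. Equation (8) gives
$$\partial_j(f'^2)=-2\,\partial_jb_1\Big(\frac{f'}{f-z_j}\Big)^2.$$
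Apply (7) to each $c_m$ and use Parseval's identity. With $\rho=1+y$, (10) and (11) yield
$$\sum_mm\,\mathbb E|c_m|^2\rho^{-2m}=4N\sum_j\mathbb E_j\Big[|\partial_jb_1|^2\,I_4\Big(\frac{f'}{f-z_j},\rho\Big)\Big]\le\frac C{y^3}\log\frac2y.$$
The left-hand side equals $-\frac\rho2\frac d{d\rho}\mathbb E\,I_4(f',\rho)$. Integrating from $1+y$ to 2 proves (3).

By subharmonicity, $\mathbb E\sup_{|w|\ge1+2y}|f'(w)|^4\le Cy^{-3}\log(2/y)$. Multiply by $y^{4(1-\beta)}$ and sum over dyadic $y$. This bounds the fourth moment of $\sup_{1<|w|\le2}(|w|-1)^{1-\beta}|f'(w)|$, which controls the Hölder norm. ∎

## 3. Proof of Theorem 1.2

### 3.1. Existence of a welding

**Approximation.** Shifting $X$ cyclically by an independent uniform time, and recentering, gives a stable bridge [7].

Suppose that $\alpha<2$. Given the ranked jumps $\theta_i$ of this bridge, their times $U_i$ are i.i.d. uniform, and the bridge is the uniformly convergent sum $\sum_i\theta_i(\mathbf 1_{U_i\le s}-s)$ [15, Theorem 16.21]. Take $k_i=\lceil J^2\theta_i\rceil$, $i\le J$, in (5). Then $Y/J^2$ converges uniformly to the bridge. If $\alpha=2$, take $k_i=1$. By Donsker's theorem for empirical processes, $\sqrt{2/J}\,Y$ converges uniformly to the bridge under a suitable coupling.

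Undoing the shift only rotates the laminations. We obtain functions $X^J$, converging uniformly to $X$, which code laminations whose maps $f^J$ satisfy Proposition 2.5. By tightness and Skorokhod's theorem, we may assume that, along a subsequence, $f^J\to f$ uniformly on $\{|w|\ge1\}$, almost surely. By Fatou's lemma, $f$ satisfies (3) and is $\beta$-Hölder for all $\beta<1/4$.

**The map $f$ respects $\approx$.** Let $[l,r]$ be an excursion interval. Fix $t\in(l,r)$ and $x\in(X_l,X_t)$. For large $J$, let $u_J$ be the last time, up to $t$, at which $X^J$ crosses the level $x$ upwards. This is a jump time, so a chord starts from it.

By right-continuity at $l$, the times $u_J$ stay in a compact subset of $(l,t]$. By (P1), $\liminf_J X^J(u_J-)>X_l=X_r$. The chord therefore ends in $(t,r)$, at a time where $X^J\le x$. Using (P1) again, its endpoints tend to $l$ and $r$ when $J\to\infty$ and then $x\downarrow X_l$. Hence $f[l]=f[r]$. By continuity, $s\approx t$ implies $f[s]=f[t]$.

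**The discs.** Each $u\in\mathcal J$ corresponds, for large $J$, to a face of the lamination. Its conformal map satisfies $\varphi^J_u[x]=f^J[\tau^J_u(x)]$, where $\tau_u^J$ is defined from $X^J$. These boundary values converge boundedly and a.e. to $f[\tau_u(x)]$, which is continuous on $\mathbb T$ by the previous step. Thus $\varphi^J_u$ converges locally uniformly to a holomorphic function $\varphi_u$ with these continuous boundary values.

By Beurling's theorem [23, Theorem 9.19], a univalent function cannot be constant on a boundary set of positive capacity. By (4) and (P2), no element of $\Sigma$ is constant on $p^{-1}(p(u))$, as announced in Section 1.3. In particular, $\varphi_u$ is not constant. Hurwitz's theorem shows that the $\varphi_u$ are univalent, and that the images of $f$ and the $\varphi_u$ are pairwise disjoint.

**There are no other identifications.** Suppose that $f[s]=f[t]=z$ and $s\not\approx t$.

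First assume that $p(s)\ne p(t)$. Exchanging $s$ and $t$ if necessary, the pair $l_t(h),r_t(h)$ separates $s$ from $t$ for all $h$ in some interval. Join each of the two pairs by a hyperbolic geodesic of $\{|w|>1\}\cup\{\infty\}$. The images are Jordan curves of the sphere which cross exactly once outside $K(f)$. They must meet again, so $f[l_t(h)]=z$ for all these $h$. This contradicts Beurling's theorem.

Otherwise $p(s)=p(t)=p(u)$ for some $u\in\mathcal J$, and $\varphi_u[x]=\varphi_u[x']=z$ for two distinct points $x,x'\in\mathbb T$. The image of the chord from $e(x)$ to $e(x')$ is a Jordan curve in $\varphi_u(\mathbb D)\cup\{z\}$, and its inside lies in the interior of $K(f)$. One of the two arcs between $x$ and $x'$ is mapped into the closure of this inside. It is also mapped into $\partial K(f)$, so $\varphi_u$ equals $z$ on this arc, which is impossible.

We have thus constructed a welding $F=(f,(\varphi_u))$.

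Finally, the image of the circle under a Hölder continuous conformal map of the disc has upper Minkowski dimension less than 2 [14, 17]. Applying this to the restrictions of $f$ to two half-annuli, we get the same bound for $\partial K(f)$.

### 3.2. Uniqueness of weak weldings

**Definition 3.1.** A *weak welding* is a family $G=(g,(\psi_u)_{u\in\mathcal J})$, with $g\in\Sigma$ and $\psi_u$ holomorphic on $\mathbb D$, such that:

* **(a)** $\sum_kk|b_k(g)|^2+\sum_u\|\psi_u\|^2\le1$;
* **(b)** for every $t$, $g[l_t(h)]=g[r_t(h)]$ for a.e. $h\in(0,H_t)$;
* **(c)** for every $u$, $\psi_u[x]=g[\tau_u(x)]$ for a.e. $x$.

The boundary values exist by Lemma 2.3. By (1), every welding is a weak welding.

**Proposition 3.2.** *Almost surely, $F$ is the only weak welding, and it satisfies (a) with equality.*

*Proof.* We use the symplectic form on $H^{1/2}(\mathbb T)$, which is classical in Teichmüller theory [22]. Let $\mathcal H$ be the Hilbert space of families $V=(V_*,(V_u)_{u\in\mathcal J})$ of functions on $\mathbb T$, each taken modulo constants. The squared norm of $V$ is the sum of $\sum_k|k||\hat v(k)|^2$ over its components $v$. Define a bounded Hermitian form by
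$$\omega(V,V')=\sum_kk\,\hat V_*(k)\overline{\hat V'_*(k)}-\sum_u\sum_kk\,\hat V_u(k)\overline{\hat V'_u(k)}.$$
The boundary values of a weak welding $G$ belong to $\mathcal H$, and
$$\omega(G,F)=1-\sum_kk\,b_k(g)\overline{b_k(f)}-\sum_u\langle\psi_u,\varphi_u\rangle,$$
where $\langle\cdot,\cdot\rangle$ is the inner product associated with $\|\cdot\|$.

It is enough to show that $\omega(G,F)=0$. Indeed, (a) and the equality case of Cauchy–Schwarz then give $g=f$, $\psi_u'=\varphi_u'$, and equality in (a). Condition (c) fixes the additive constants.

*Step 1: test families.* For a Lipschitz function $\lambda$, consider the two types of families $\chi$ below, whose other components are constant:

* $\chi_*(s)=\lambda\big(\min_{[s\wedge t,s\vee t]}H\big)$, for some $t$;
* $\chi_*=\lambda\circ\pi_u$ and $\chi_u=\lambda$, for some $u$, with $\lambda$ defined on $\mathbb T$.

Their components are Hölder and of bounded variation, so $\chi\in\mathcal H$. By Lemma 2.3(i), each Fourier sum in $\omega(G,\chi)$ is a Stieltjes integral, such as $\frac i{2\pi}\int g[s]\,d\overline{\chi_*}(s)$. Thus, up to the factor $i/2\pi$, $\omega(G,\chi)$ equals respectively
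$$\int_0^{H_t}\big(g[l_t(h)]-g[r_t(h)]\big)\overline{\lambda'(h)}\,dh\qquad\text{or}\qquad\int_0^1\big(g[\tau_u(x)]-\psi_u[x]\big)\overline{\lambda'(x)}\,dx .$$
Both vanish. It remains to show that $F$ is a weak limit in $\mathcal H$ of finite sums of test families. From now on, constants may depend on $X$ and $f$.

*Step 2: a covering estimate.* Since $f$ is Hölder and $\partial K(f)$ has Minkowski dimension less than 2, the area of $f(\{1<|w|<1+y\})$ is $O(y^c)$ for some $c>0$. Hence $\sum_{k\ge1/y}k|b_k|^2=O(y^c)$, and $f[\cdot]\in H^\kappa(\mathbb T)$ for some $\kappa\in(1/2,1)$. For every arc $I$, the Sobolev embedding gives
$$(\operatorname{osc}_If)^2\le C|I|^{2\kappa-1}\iint_{I\times I}\frac{|f[s]-f[t]|^2}{|s-t|^{1+2\kappa}}\,ds\,dt.$$

Suppose that $f$ oscillates by at least $\varepsilon$ on each of $m$ nonoverlapping arcs. At least half of them have length at most $2/m$. Summing over those gives $m\varepsilon^2\le Cm^{1-2\kappa}$. Therefore, with $q=1/\kappa<2$, the circle can be cut into $O(\varepsilon^{-q})$ arcs on which $f$ oscillates by at most $\varepsilon$.

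Take $M=\lceil\varepsilon^{-12}\rceil$ in Lemma 2.2. Move each cutting point to the next point among $t_1,\dots,t_M$, and add the point 0. Since $f$ is $1/5$-Hölder, for small $\varepsilon$ we obtain $O(\varepsilon^{-q})$ times such that $f$ oscillates by at most $2\varepsilon$ between any two consecutive ones.

*Step 3: interpolation.* Let $\mathcal R\subset\mathcal R(M)$ be the subtree spanned by these times. If $\alpha<2$, replace each branching point of $\mathcal R$ by its loop, and let the incident edges end at their attachment points. This gives a graph $\Gamma$ with $O(\varepsilon^{-q})$ edges and loop arcs. If $\alpha=2$, take $\Gamma=\mathcal R$.

Each vertex of $\Gamma$ is a point of $\mathbb T/{\approx}$, and so carries a value of $f$. Interpolate these values linearly along the edges and loop arcs. For $s\in\mathbb T$, let $\chi_*(s)$ be the interpolated value at the point of $\mathcal R$ closest to $p(s)$. If that point has been replaced by the loop of $u$, use the point $\pi_u(s)$ of the loop. Finally, put $\chi_u=\chi_*\circ\tau_u$ for every $u$. Modulo constants, $\chi$ is a finite sum of test families, one for each edge of $\mathcal R$ and one for each loop of $\Gamma$.

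As $s$ runs over an arc $I$ between consecutive chosen times, the corresponding point follows a path in $\Gamma$. Each vertex of this path is represented by a time in $I$. So $\chi_*(s)$ is a convex combination of two values of $f$ on $I$, and the increment along each edge or loop arc is at most $2\varepsilon$. Consequently:

* each component of $\chi$ is uniformly within $2\varepsilon$ of the corresponding component of $F$;
* the total variations of the components add up to $O(\varepsilon^{1-q})$;
* by Lemma 2.2 and (4), each component is $\gamma$-Hölder with constant at most $\varepsilon^{-C}$.

*Step 4: bounded energy.* Write $\delta_rv(s)=v(s+r)-v(s)$. The squared $H^{1/2}$ norm of $v$ is comparable to $\int_0^{1/2}r^{-2}\int_{\mathbb T}|\delta_rv|^2\,ds\,dr$, and $\int_{\mathbb T}|\delta_rv|$ is at most $r$ times the total variation of $v$. For each component, we have the two pointwise bounds
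$$|\delta_r\chi|^2\le4|\delta_rF|^2+8\varepsilon|\delta_r\chi|,\qquad|\delta_r\chi|^2\le\varepsilon^{-C}r^\gamma|\delta_r\chi|.$$
We use the first for $r\ge r_0$ and the second for $r<r_0$. Summing over components,
$$\|\chi\|_{\mathcal H}^2\le C'\Big(\|F\|_{\mathcal H}^2+\varepsilon^{2-q}\log\frac1{r_0}+\varepsilon^{1-q-C}r_0^\gamma\Big).$$
If $r_0$ is a large enough power of $\varepsilon$, this stays bounded as $\varepsilon\to0$, because $q<2$. All Fourier coefficients of $\chi$ converge to those of $F$. Thus $\chi\to F$ weakly in $\mathcal H$, and $\omega(G,F)=0$. ∎

In particular, the welding is unique. Two conditionally independent copies of $F$ given $X$ coincide, so $F$ is a measurable function of $X$.

Each $\varphi_u(\mathbb D)$ is a component of the interior of $K(f)$, because its boundary lies in $\partial K(f)$. Equality in (a) says that these domains account for the whole area of $K(f)$, so there is no other component. This completes the proof of Theorem 1.2.

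## 4. Proof of Theorem 1.3

It suffices to prove the convergence along a subsequence of any given subsequence. By Lemma 2.1 and Skorokhod's theorem, we may assume that (2) holds almost surely and that $\sup_nA_n<\infty$. The rest of the argument is deterministic.

### 4.1. Convergence of the true forms

**Discs around the large vertices.** Let $v$ be a nonroot vertex of $\mathcal T_n$ with $d\ge2$ incident edges, visited by the contour at times $s_0<\dots<s_{d-1}$. Use the coordinate $w=e(s-iy)$, $y\ge0$, in which each edge has length $1/(2n)$. The half-discs of radius $1/(4n)$ centered at the $s_c$ are glued along the edges at $v$. They form a flat cone of angle $d\pi$, which a power map identifies with $\mathbb D$.

This gives a univalent map $\psi_v:\mathbb D\to\mathbb C$ which sends 0 to the position of $v$, and $d$ equally spaced radii into the edges at $v$. Evaluating halfway along the bisector of each half-disc, we get, after a rotation of $\mathbb D$,
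$$\psi_v\big(2^{-2/d}e(c/d)\big)=f_n\big(e^{\pi/(4n)}e(s_c)\big),\qquad0\le c<d.\tag{12}$$
The images of the $\psi_v$ are pairwise disjoint, and they avoid $f_n(\{|w|>e^{\pi/(2n)}\})$.

For $u\in\mathcal J$, let $v_n(u)$ be the vertex whose jump in $X^{(n)}$ converges to the jump of $X$ at $u$. Its degree is equivalent to $\Delta_ua_n$. By compactness, every subsequence has a further subsequence along which $f_n\to g$ and $\psi_{v_n(u)}\to\psi_u$ locally uniformly, for all $u$. We check that $(g,(\psi_u))$ is a weak welding.

**Condition (a).** For $\rho>1$, any finite set of times $u$, and large $n$, comparing areas gives
$$\sum_u\|\psi_{v_n(u)}\|^2\le\rho^2-\sum_kk|b_k(f_n)|^2\rho^{-2k}.$$
We let $n\to\infty$, then $\rho\downarrow1$.

**Condition (b).** Define $l^n_t(h)$ and $r^n_t(h)$ from $C^{(n)}$. These two times code the same point of $\mathcal T_n$, so $f_n$ takes the same value at both. They converge to $l_t(h)$ and $r_t(h)$ for all but countably many $h<H_t$. The corresponding image measures are $A_n$-regular above scale 0. We conclude by Lemma 2.3(ii), applied on compact intervals of heights.

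**Condition (c).** Let $v=v_n(u)$, and let $j_1<j_2<\cdots$ be the depth-first indices of its children. Then $j_{c+1}$ is the first time from $j_1$ on at which $W^{[n]}$ has decreased by $c$. The contour first visits the vertex of index $j$ at time $2j$ minus its height, and all heights are $o(n)$. Hence $s_{\lfloor xd\rfloor}\to\tau_u(x)$ at every continuity point $x\in(0,1)$ of $\tau_u$.

The indices of the vertices first visited during an arc $I$ differ by at most $2n|I|$. By Lemma 2.1, the number of times $s_c$ in $I$ is at most $2+A_na_n(2|I|)^\gamma$. Since $d\sim\Delta_ua_n$ and $1/a_n=O(n^{-\gamma})$, the image of Lebesgue measure under $x\mapsto s_{\lfloor xd\rfloor}$ is regular above scale $1-e^{-\pi/(4n)}$, uniformly in $n$. Likewise, its image under $x\mapsto\lfloor xd\rfloor/d$ is uniformly regular above scale $1-2^{-2/d}$. We apply Lemma 2.3(ii) to both sides of (12), with $c=\lfloor xd\rfloor$, and obtain (c).

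By Proposition 3.2, every subsequential limit equals $F$. Therefore $f_n\to f$ and $\psi_{v_n(u)}\to\varphi_u$ locally uniformly. In particular, the position of $v_n(u)$ tends to $\varphi_u(0)$.

**Hausdorff convergence.** By Carathéodory's kernel theorem, $K(f_n)$ is eventually contained in any given neighborhood of $K(f)$, and every point of $\partial K(f)$ is a limit of points of $K(f_n)$. Moreover, $K(f_n)$ contains the images under $\psi_{v_n(u)}$ of $d\to\infty$ equally spaced radii. So every point of $\varphi_u(\mathbb D)$ is also such a limit. By the description of $K(f)$ in Theorem 1.2, $K(f_n)\to K(f)$ for the Hausdorff distance.

### 4.2. The Gaussian case

Let $\alpha=2$ and $\varepsilon>0$. Take $M$ so large that $f$ oscillates by at most $\varepsilon$ on each arc delimited by $0,t_1,\dots,t_M$. The tree $\mathcal R(M)$ is binary. Hence, for large $n$, the subtree of $\mathcal T_n$ spanned by these times has the same shape, and the rescaled heights of its vertices converge.

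For each edge of $\mathcal R(M)$, choose a closed interval of heights interior to this edge, and a sample time $t$ descending from it. Fix a small $y>0$. By Lemma 2.3(i), for each large $n$ there is a height $h$ in this interval such that $f_n$ varies by $O(y^{\gamma/2})$ along the radial segments $1\le|w|\le1+y$ above $l^n_t(h)$ and $r^n_t(h)$. The constant does not depend on $n$ or $y$.

Cut $\mathcal T_n$ at the points so chosen. There is one piece for each vertex $b$ of $\mathcal R(M)$. The contour times of this piece lie in those of the arcs above which contain a time $s_b$ with $p(s_b)=b$. On these arcs, $f$ is within $\varepsilon$ of $f[s_b]$, a value which depends only on $b$.

Consider the image under $f_n$ of the part of $\{1\le|w|\le1+y\}$ lying above the piece. All points of the piece, except the cut points, are interior to this compact set. Its boundary is therefore contained in the images of the chosen radial segments and of arcs of $\{|w|=1+y\}$. On the latter, $f_n\to f$ uniformly. A compact set lies in the convex hull of its boundary, so
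$$\limsup_{n\to\infty}\sup_{s\in\mathbb T}|f_n[s]-f[s]|\le2\varepsilon+O(y^{\gamma/2}).$$
We let $y\to0$, then $\varepsilon\to0$. The maximum principle gives uniform convergence on $\{|w|\ge1\}$, which completes the proof of Theorem 1.3. ∎

## References

1. D. Aldous, G. Miermont and J. Pitman. The exploration process of inhomogeneous continuum random trees, and an extension of Jeulin's local time identity. *Probab. Theory Related Fields* 129 (2004).
2. D. Aldous and J. Pitman. The standard additive coalescent. *Ann. Probab.* 26 (1998).
3. J. Bertoin. Eternal additive coalescents and certain bridges with exchangeable increments. *Ann. Probab.* 29 (2001).
4. J. Bertoin and G. Miermont. The cut-tree of large Galton–Watson trees and the Brownian CRT. *Ann. Appl. Probab.* 23 (2013).
5. P. Biane. Shabat polynomials and harmonic measure. *Séminaire de Probabilités* XLII (2009).
6. C. J. Bishop. True trees are dense. *Invent. Math.* 197 (2014).
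7. L. Chaumont. Excursion normalisée, méandre et pont pour les processus de Lévy stables. *Bull. Sci. Math.* 121 (1997).
8. N. Curien and I. Kortchemski. Random stable looptrees. *Electron. J. Probab.* 19 (2014).
9. D. Dieuleveut. The vertex-cut-tree of Galton–Watson trees converging to a stable tree. *Ann. Appl. Probab.* 25 (2015).
10. T. Duquesne. A limit theorem for the contour process of conditioned Galton–Watson trees. *Ann. Probab.* 31 (2003).
11. T. Duquesne and J.-F. Le Gall. Random trees, Lévy processes and spatial branching processes. *Astérisque* 281 (2002).
12. T. Duquesne and J.-F. Le Gall. Probabilistic and fractal aspects of Lévy trees. *Probab. Theory Related Fields* 131 (2005).
13. V. Féray and I. Kortchemski. The geometry of random minimal factorizations of a long cycle via biconditioned bitype random trees. *Ann. H. Lebesgue* 1 (2018).
14. P. W. Jones and N. G. Makarov. Density properties of harmonic measure. *Ann. of Math.* 142 (1995).
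15. O. Kallenberg. *Foundations of Modern Probability*, 2nd ed. Springer, 2002.
16. I. Kortchemski. Random stable laminations of the disk. *Ann. Probab.* 42 (2014).
17. P. Koskela and S. Rohde. Hausdorff dimension and mean porosity. *Math. Ann.* 309 (1997).
18. S. K. Lando and A. K. Zvonkin. *Graphs on Surfaces and Their Applications*. Springer, 2004.
19. P. Lin and S. Rohde. Conformal welding of dendrites. Preprint; see also P. Lin, Ph.D. thesis, University of Washington, 2019.
20. C. Marzouk. Scaling limits of discrete snakes with stable branching. *Ann. Inst. H. Poincaré Probab. Statist.* 56 (2020).
21. G. Miermont. Self-similar fragmentations derived from the stable tree II: splitting at nodes. *Probab. Theory Related Fields* 131 (2005).
22. S. Nag and D. Sullivan. Teichmüller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle. *Osaka J. Math.* 32 (1995).
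23. Ch. Pommerenke. *Boundary Behaviour of Conformal Maps*. Springer, 1992.
24. P. Thévenin. A geometric representation of fragmentation processes on stable trees. *Ann. Probab.* 49 (2021).
25. W. P. Thurston, H. Baik, Y. Gao, J. H. Hubbard, Tan Lei, K. A. Lindsey and D. P. Thurston. Degree-$d$-invariant laminations. arXiv:1906.05324.
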